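\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\bsq}{\hfill$\blacksquare$\medskip}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\be}{{\bf e}}
\newcommand{\bu}{{\bf u}}
\newcommand{\bv}{{\bf v}}
\newcommand{\bz}{{\bf z}}
\newcommand{\ep}{\epsilon}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{center}
{\large\bf Cantor Set Spectra of Positive Measure for a Family of\\
Piecewise-Linear Area-Preserving Plane Maps}\\ \bigskip
(December 2026)\\ \bigskip
{\bf ABSTRACT}
\end{center}

Orbits of the plane map $T_{\mu\nu}(x,y)=(\mu|x|+\nu x-y,\,x)$ are solutions of a nonlinear difference equation of Schr\"odinger type with energy $E=2-\nu$. Lagarias and Rains proved that the set $Spec_\infty[\mu]$ of energies admitting a nonzero bounded solution is a Cantor set when $\mu$ is transcendental, and conjectured that it always has positive measure. We prove that it is a Cantor set of positive measure for every $\mu\ne0$. The map has invariant circles whenever its rotation number is irrational with irrationality exponent less than $3$, and the constant $3$ is best possible. For $\mu\neq0$ the energies at which the map has a dense orbit form a residual subset of $Spec_\infty[\mu]$ of Hausdorff dimension exactly $2/3$. We also prove that the maps of finite order are dense among those having a nonzero bounded orbit.

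\section{Introduction}

The subject of this paper is the family of area-preserving homeomorphisms
\begin{equation}
T_{\mu\nu}(x,y)=(\mu|x|+\nu x-y,\;x),\qquad (\mu,\nu)\in\RR^2 .
\end{equation}
Each is linear on the two half-planes $x\ge0$ and $x\le0$. The points $(x_n,x_{n-1})$ form an orbit exactly when
\begin{equation}
x_{n+1}=\mu|x_n|+\nu x_n-x_{n-1}.
\end{equation}
With $E=2-\nu$ this becomes the eigenvalue equation
\begin{equation}
-x_{n+1}+2x_n-x_{n-1}+\mu\,{\rm sgn}(x_n)\,x_n=Ex_n
\end{equation}
of a discrete Schr\"odinger operator whose potential depends on the sign of the solution.

Following Lagarias and Rains \cite{LR1,LR2,LR3}, let $\Omega_P\subset\Omega_B\subset\Omega_{SB}$ be the sets of parameters for which $T_{\mu\nu}$ has, respectively, finite order, only bounded orbits, and some nonzero bounded orbit. The {\em $l_\infty$-spectrum} is
$$Spec_\infty[\mu]=\{2-\nu:\ (\mu,\nu)\in\Omega_{SB}\}.$$
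In the linear case $\mu=0$ it is the interval $[0,4]$. The main theorem of \cite{LR3} says that it is a Cantor set for all $\mu$ outside an exceptional set of algebraic numbers. That paper asks whether any $\mu\ne0$ is exceptional. On numerical evidence it also proposes the second of the following conjectures; the first is from \cite{LR2}.

\medskip\noindent{\bf Conjecture A.} {\em Parameters giving a map of finite order, or a map with a piecewise conic invariant circle, are dense in $\Omega_{SB}$.}

\medskip\noindent{\bf Conjecture B.} {\em For all $\mu$ the set $Spec_\infty[\mu]$ has positive length, and $\Omega_{SB}$ has positive area.}

\medskip
Our main result (Theorem \ref{main}) is that $\mu=0$ is the only exceptional value and that Conjecture B is true. We also prove Conjecture A in a stronger form, and we show that some of the maps have dense orbits.

There are two main steps. The first is a short order argument showing that of two adjacent Farey fractions, at least one is the rotation number on a whole interval of energies. It replaces the resultant computation of \cite{LR3}, and needs no hypothesis on $\mu$ except $\mu\ne0$. The second is a linearization theorem for the circle map induced by $T_{\mu\nu}$ on rays. For $\mu\ne0$ this map is not $C^2$, so the usual theorems do not apply to it. We use instead the fact that the Wronskian of two nearby orbits is almost constant.

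Earlier work gave invariant circles with irrational rotation number in two situations. Herman \cite[VIII.5.1]{He86} treated rotation numbers with bounded partial quotients. Lagarias and Rains \cite{LR2} treated maps for which $(0,1)$ and $(0,-1)$ lie on one orbit. Both sets of parameters have area zero. The second lies on algebraic curves, studied further by Roberts, Saito and Vivaldi \cite{RSV}. Beardon, Bullett and Rippon \cite{BBR} studied the maps of finite order and conjectured that $\Omega_P$ is dense in $\Omega_B$. Herman \cite[p.~221]{He86} conjectured that the Froeschl\'e group, a group of piecewise-linear maps that contains every $T_{\mu\nu}$, has an element with a dense orbit. It was suggested in \cite{BBR} that one might be found with $\nu=0$.

Several of our methods come from the theory of smooth circle diffeomorphisms. For linearization see Herman \cite{He79}, Yoccoz \cite{Yo}, Katznelson and Ornstein \cite{KO} and Khanin and Teplinsky \cite{KT}; sharp regularity conditions for $C^2$ maps of bounded type are given by Li and Wang \cite{LW}. For the measure of parameter sets see Herman \cite{He77}, Tsujii \cite{Ts}, Graczyk \cite{Gr} and Matsumoto \cite{Ma}. Particular borrowings are noted where they occur.

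The results are stated in \S2 and proved in \S\S3--8. Some open questions are collected in \S9.

\paragraph{Notation.} We put $\be(\theta)=(\cos\theta,\sin\theta)$ and $\bv_\pm=(0,\pm1)$. A homogeneous function on $\RR^2$ is regarded as a function of $\theta$ by restriction to the unit circle; its maximum, minimum and oscillation are taken there. The length of an interval or arc $J$ is $|J|$, and $\langle x\rangle$ is the distance from $x$ to $\ZZ$. Fractions are in lowest terms. The positive constants $C,c$, and those implied by $\asymp$, depend only on a bound for $|\mu|+|\nu|$ unless we say otherwise.

\section{Summary of Results}

The map $T=T_{\mu\nu}$ permutes the rays from the origin, and so induces a circle map $S$, whose rotation number $r=r(\mu,\nu)$ lies in $[0,\frac12]$. We work with $\nu$ in place of $E$, and write
$$\Sigma_\mu=\{\nu:(\mu,\nu)\in\Omega_{SB}\},\qquad I_\mu(\rho)=\{\nu:r(\mu,\nu)=\rho\}.$$
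The {\em rotation interval} $I_\mu(\rho)$ is {\em degenerate} if it is a single point. Our main result is the following.

\begin{theorem}\label{main}
{\rm (1)} For every $\mu\neq0$ the set $Spec_\infty[\mu]$ is a Cantor set.

{\rm (2)} For every $\mu$, each open interval that meets $Spec_\infty[\mu]$ meets it in a set of positive Lebesgue measure. Each open subset of $\RR^2$ that meets $\Omega_{SB}$ meets it in a set of positive area.
\end{theorem}

In \S4 we deduce part (1) from the next result.

\begin{theorem}\label{farey}
Let $\mu\ne0$, and let $0<\frac pq<\frac{p'}{q'}<\frac12$ with $qp'-pq'=1$. Then $I_\mu(p/q)$ and $I_\mu(p'/q')$ are not both degenerate.
\end{theorem}

The {\em irrationality exponent} of an irrational number $r$ with convergents $p_n/q_n$ is
$$\tau(r)=1+\limsup_{n\to\infty}\frac{\log q_{n+1}}{\log q_n}.$$
It equals $2$ for almost all $r$. In \S5 we prove the following theorem, and in \S6 we derive Theorem \ref{main}(2) from it.

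\begin{theorem}\label{lin}
If $r$ is irrational and $\tau(r)<3$, then $T$ preserves a continuous function $H$ which is homogeneous of degree $2$ and positive away from the origin. In particular every nonzero orbit lies on an invariant circle.
\end{theorem}

In \S7 we measure the set where this conclusion fails.

\begin{theorem}\label{dense}
Let $D_\mu\subset\Sigma_\mu$ be the set of $\nu$ for which $T_{\mu\nu}$ has an orbit dense in $\RR^2$.

{\rm (1)} For $\mu\ne0$ the set $D_\mu$ is residual in $\Sigma_\mu$.

{\rm (2)} For $\mu\ne0$ the set $D_\mu$ has Hausdorff dimension $2/3$, and the number $3$ in Theorem \ref{lin} cannot be increased.

{\rm (3)} For uncountably many $\mu\in(0,2)$ the map $T_{\mu0}$ has a dense orbit.
\end{theorem}

This confirms Herman's conjecture and the suggestion of \cite{BBR}. Only countably many points of $\Sigma_\mu$ have rational rotation number. So by Herman's dichotomy, recalled in \S3, all solutions are bounded at almost every energy in the spectrum.

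The last result, proved in \S8, implies both Conjecture A and the density conjecture of \cite{BBR}.

\begin{theorem}\label{per}
The closure of $\Omega_P$ is $\Omega_{SB}$.
\end{theorem}

\section{The Circle Map}

Let $f=f_{\mu\nu}$ be the lift of $S$ to $\RR$ with $f(\pi/2)=\pi$. It is $C^1$ in $(\mu,\nu,\theta)$, and $\log f'$ is Lipschitz. Write $T^j\be(\theta)=(x_j,x_{j-1})$. A computation for $N=1$ and the chain rule give
\begin{equation}\label{der}
(f^N)'=\frac1{\|T^N\be\|^2},\qquad
\partial_\nu f^N=-\frac{\sum_{j=0}^{N-1}x_j^2}{\|T^N\be\|^2},\qquad
\partial_\mu f^N=-\frac{\sum_{j=0}^{N-1}x_j|x_j|}{\|T^N\be\|^2}.
\end{equation}
Thus $-1\le\partial_\nu f\le0$, and $f^N(\theta)$ is strictly decreasing in $\nu$ when $N\ge2$. We use the following known results.

\begin{itemize}
\item[(A)] The function $r$ is continuous, and for each $\mu$ it is nonincreasing in $\nu$ with range $[0,\frac12]$. The sets $I_\mu(0)$ and $I_\mu(\frac12)$ are half-lines, and $I_\mu(\rho)$ is degenerate for irrational $\rho$. For rational $\rho$, the map has finite order if $I_\mu(\rho)$ is degenerate, and has finite order nowhere in $I_\mu(\rho)$ otherwise. The set $\Omega_{SB}$ is closed, and $\Sigma_\mu$ consists of the endpoints of all the rotation intervals. (\cite[Theorem 2.2]{LR1}, \cite[Theorems 2.1, 3.2]{LR3}.)
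\item[(B)] If $r$ is rational and $T$ is not of finite order, then $\|T^n\bv\|\to\infty$ as $n\to\infty$ for some $\bv$. (\cite[Theorem 2.4]{LR1}.)
\item[(C)] If $S^m\bv_+=\bv_-$ with $m\ge1$, then $T^m\bv_+=\bv_-$. (\cite[Theorem 3.4]{LR1}.)
\item[(D)] If $r$ is irrational, then either $T$ preserves a function $H$ as in Theorem \ref{lin}, or $T$ has a dense orbit. (\cite[VIII.2.4]{He86}; this is the Gottschalk--Hedlund dichotomy for the cocycle $\log f'$.)
\item[(E)] If $r$ is irrational and $S^m\bv_+=\bv_-$, then $H$ exists, and agrees with a quadratic form on each of finitely many sectors covering the plane. (\cite[Theorems 2.2, 3.4]{LR2}.)
\end{itemize}
When $r$ is rational, no orbit of $S$, and hence no orbit of $T$, is dense. From (A) we also obtain:
\begin{equation}\label{nonconst}
\mbox{$r(\mu,\cdot)$ is nonconstant on every open interval that meets $\Sigma_\mu$.}
\end{equation}

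\begin{lemma}\label{shear}
Let $\bz$ be a unit vector. Let $P$ and $P'$ be the matrices of $T^N$ just clockwise and just counterclockwise of $\bz$. Then
$$P'\bv-P\bv=2\mu\kappa\,\det(\bv,\bz)\,T^N\bz,\qquad \kappa=\sum\pm\|T^j\bz\|^{-2},$$
where the sum is over those $0\le j<N$ with $S^j\bz=\bv_\pm$.
\end{lemma}

\paragraph{Proof.} Put $U_\bz^t\bv=\bv+t\det(\bv,\bz)\bz$. The claim is that $P'=PU_\bz^{2\mu\kappa}$, and for $N=1$ this is immediate from the definition of $T$. The general case follows by composition, because $U^t_\bz U^{t'}_\bz=U^{t+t'}_\bz$, $U^t_{\lambda\bz}=U^{\lambda^2t}_\bz$, and $AU^t_\bz A^{-1}=U^t_{A\bz}$ for $A\in SL(2,\RR)$. \bsq

The role of orbits joining $\bv_+$ to $\bv_-$ was recognized in \cite{BBR,LR2,RSV}. We need it in the following form.

\begin{lemma}\label{fin}
Suppose that $r=p/q$.

{\rm (1)} If $\mu\ne0$ and $T$ has finite order, then $T^q=I$, and $S^m\bv_+=\bv_-$ for some $m$ with $2\le m\le q-2$.

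{\rm (2)} If $S^m\bv_+=\bv_-$ for some $m$ with $1\le m\le q-2$, then $T^q=I$.
\end{lemma}

\paragraph{Proof.} (1) Every point has exact period $q$ under $S$, and so $T^q=I$ by \eqref{der}. Hence $\kappa=0$ in Lemma \ref{shear} for $\bz=\bv_+$ and $N=q$. The term $j=0$ must be cancelled, so $S^m\bv_+=\bv_-$ with $0<m<q$. Since $T\bv_\pm=(\mp1,0)$, we have $m\ne1,q-1$.

(2) A periodic orbit of $S$ cuts the circle into $q$ open arcs, which $S$ permutes cyclically. We claim that $T^q$ is linear over one such arc $J$ with $|J|<\pi$. If $\bv_+$ is on the orbit, so are all four half-axes, and any arc will do. Otherwise let $J$ contain $\bv_+$. The points $(-1,0)$ and $(1,0)$ lie in $SJ$ and $S^{m+1}J$, both different from $J$, so $|J|<\pi$. The only ray in $J$ that meets the $y$-axis in fewer than $q$ steps is $\bv_+$. It does so at times $0$ and $m$ only, and $\kappa=0$ by (C). This proves the claim.

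Both boundary rays of $J$ are eigenvectors of the matrix of $T^q$ over $J$. Their positive eigenvalues are equal by \eqref{der}, since the rays lie on one periodic orbit. The determinant is $1$, so the matrix is $I$. The images of the closed sector over $J$ cover the plane, whence $T^q=I$. \bsq

\section{Cantor Set Spectra}

\paragraph{Proof of Theorem \ref{farey}.} Suppose that both intervals are degenerate. Let $f$ and $g$ be the lifts with rotation numbers $p/q$ and $p'/q'$. The corresponding plane maps have finite order by (A), and $g^N>f^N$ for $N\ge2$ by \eqref{der}. Lemma \ref{fin}(1) gives integers $k$ and $m$, with $2\le m\le q-2$, such that
$$f^m(\tfrac\pi2)=\tfrac{3\pi}2+2\pi k,\qquad f^{q-m}(\tfrac{3\pi}2)=\tfrac\pi2+2\pi(p-k).$$
List the numbers $g^i(\frac\pi2)+2\pi l$, for $i,l\in\ZZ$, in increasing order as $(\theta_i)_{i\in\ZZ}$, with $\theta_0=\frac\pi2$. Then $g(\theta_i)=\theta_{i+p'}$ and $\theta_i+2\pi=\theta_{i+q'}$. By Lemma \ref{fin}(1) again, $\frac{3\pi}2=\theta_j$ for some $j$. The inequalities $g^m(\frac\pi2)>f^m(\frac\pi2)$ and $g^{q-m}(\frac{3\pi}2)>f^{q-m}(\frac{3\pi}2)$ now read
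\begin{equation}\label{two}
mp'-j-kq'\ge1,\qquad j+(q-m)p'-(p-k)q'\ge1 .
\end{equation}
Adding them gives $qp'-pq'\ge2$, a contradiction. \bsq

\paragraph{Proof of Theorem \ref{main}(1).} By (A) the set $\Sigma_\mu$ is compact and nonempty. Let $J$ be an open interval that meets it. By \eqref{nonconst}, $r(\mu,J)$ contains an open interval. Hence $J$ contains infinitely many parameters with irrational rotation number, and $\Sigma_\mu$ is perfect. This open interval also contains two consecutive convergents of an irrational number. By Theorem \ref{farey}, $J$ contains a nondegenerate rotation interval, whose interior misses $\Sigma_\mu$. So $\Sigma_\mu$ contains no interval. \bsq

The proof also shows that endpoints of nondegenerate rotation intervals are dense in $\Sigma_\mu$.

\section{Invariant Circles}

In this section $r=[0;a_1,a_2,\ldots]$ is irrational, with convergents $p_n/q_n$. Put $\eta_n=|q_nr-p_n|\asymp1/q_{n+1}$. By Denjoy's theorem $S$ is conjugate to a rotation; let $\omega$ be its invariant probability measure. Let $\Delta_n(\theta)$ be the arc from $\theta$ to $f^{q_n}(\theta)-2\pi p_n$. It has $\omega$-measure $\eta_n$, and the $\omega$-mean of its length is $2\pi\eta_n$. Put $\ell_n=\max_\theta|\Delta_n(\theta)|$. The following facts are classical \cite{He79,KT}.

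\begin{itemize}
\item[(i)] (Denjoy's inequality.) $(f^{q_n})'\asymp1$. Hence $\|T^{q_n}\bv\|\asymp\|\bv\|$ and $\int\log f'\,d\omega=0$.
\item[(ii)] The arcs $S^j\Delta_n(\theta)$, $0\le j<q_{n+1}$, have disjoint interiors. Any $q_{n+1}$ consecutive points of an orbit meet every closed arc of $\omega$-measure $2\eta_n$.
\item[(iii)] The points within $\omega$-distance $4\eta_n$ of $\theta$ form an arc of length at most $C|\Delta_n(\theta)|$.
\item[(iv)] $\ell_{n+1}\le\ell_n$ and $\ell_{n+2}\le(1-c)\ell_n$.
\end{itemize}
Here (iii) and (iv) follow from (i). For (iv), note that $\Delta_n(\theta)$ contains the disjoint arcs $\Delta_{n+2}(\theta)$ and $S^{-q_{n+1}}\Delta_{n+2}(\theta)$.

\begin{lemma}\label{wr}
Suppose that the arcs $S^jJ$, $0\le j<N$, have length at most $\ell\le c$ and cover no point more than four times. Then for $\bu,\bv$ in the sector over $J$,
$$\det(T^N\bu,T^N\bv)=(1+O(\ell))\det(\bu,\bv).$$
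\end{lemma}

\paragraph{Proof.} If $\bu$ and $\bv$ have first coordinates $x$ and $x'$, then
$$\det(T\bu,T\bv)-\det(\bu,\bv)=\mu(|x|x'-x|x'|).$$
This vanishes unless the $y$-axis separates $\bu$ from $\bv$. In that case, if $\delta$ is the angle between them, then $|xx'|\le\|\bu\|\|\bv\|\sin^2\delta=|\det(\bu,\bv)|\sin\delta$. So at most eight of the $N$ steps change the determinant, each by a factor $1+O(\ell)$. \bsq

Fix $n_0$, depending only on a bound for $|\mu|+|\nu|$, so that $\ell_{n_0}$ is sufficiently small. For $n\ge n_0$ define
$$w_n(\bv)=|\det(\bv,T^{q_n}\bv)|,\qquad \bar w_n=\int w_n\,d\omega .$$
The function $w_n$ is homogeneous of degree $2$. By (i), $w_n(\theta)\asymp|\Delta_n(\theta)|$ and $\bar w_n\asymp1/q_{n+1}$. It plays the part of the displacement $|f^{q_n}(\theta)-\theta-2\pi p_n|$ in the method of Yoccoz \cite{Yo}. Lemma \ref{wr} and (ii) show that it is almost invariant:
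\begin{equation}\label{inv}
w_n(T^j\bv)=(1+O(\ell_n))\,w_n(\bv),\qquad 0\le j\le q_{n+1}.
\end{equation}
For $n>n_0$ put $R_n=w_n/w_{n-1}$ and $\sigma_n=\bar w_n/\bar w_{n-1}\asymp1/a_{n+1}$. Then $R_n$ is constant on rays, $R_n\le C$ by (iii), and $\sigma_n$ is a weighted mean of $R_n$. By \eqref{inv},
\begin{equation}\label{Rinv}
R_n(S^j\theta)=(1+O(\ell_{n-1}))\,R_n(\theta),\qquad0\le j\le q_n .
\end{equation}

\begin{lemma}\label{key}
For $n>n_0$ we have
$$|R_n-\sigma_n|\le C\ell_{n-1}\qquad\mbox{and}\qquad|\log(R_n/\sigma_n)|\le Ca_{n+1}\ell_{n-1}.$$
\end{lemma}

\paragraph{Proof.} Fix $\theta$, and write $\ell=\ell_{n-1}$ and $L=|\Delta_{n-1}(\theta)|$. Let $\bv_i=T^{iq_{n-1}}\be(\theta)$ for $i=0,1,2$, and let $J$ be the short arc from $\bv_0$ to $\bv_2$. Consider the chord
$$\bu(\xi)=(1-\xi)\bv_0+\xi\bv_2,\qquad0\le\xi\le1.$$
On it $\|\bu\|\asymp1$ and $w_{n-1}(\bu)\asymp L$, by (i) and (iii). The ray through $\bv_1$ meets it at the value $\xi_1$ given by $\xi_1/(1-\xi_1)=w_{n-1}(\bv_0)/w_{n-1}(\bv_1)$. So $c\le\xi_1\le1-c$, by \eqref{inv}.

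Let $N$ be $q_{n-1}$ or $q_n$. By (ii), Lemma \ref{wr} applies to $J$ with length bound $2\ell$, and Cramer's rule gives
$$T^N\bu(\xi)=(1+O(\ell))(1-\xi)\,T^N\bv_0+(1+O(\ell))\,\xi\,T^N\bv_2 .$$
Also $|\det(\bu(\xi),T^N\bv_i)|\le CL$, by (i) and (iii). Hence $w_{n-1}(\bu(\xi))$ and $w_n(\bu(\xi))$ each differ from a quadratic polynomial in $\xi$ by $O(\ell L)$. The same is therefore true of
$$\psi(\xi)=w_n(\bu(\xi))-R_n(\theta)\,w_{n-1}(\bu(\xi)).$$
By \eqref{Rinv}, $\psi=O(\ell L)$ at the three well separated points $0,\xi_1,1$. Lagrange interpolation shows that $\psi=O(\ell L)$ on $[0,1]$. Thus $|R_n-R_n(\theta)|\le C\ell$ on $J$. Every orbit enters $J$ in fewer than $q_n$ steps, so \eqref{Rinv} extends this bound to the whole circle. The first inequality follows.

It implies the second when $a_{n+1}\ell$ is below a small constant. In general, given $\theta$ and $\theta'$, choose $0\le j<q_{n+1}$ with $S^j\theta$ within $\omega$-distance $\eta_n$ of $\theta'$. Then $R_n(S^j\theta)\asymp R_n(\theta')$ by (iii). At most $a_{n+1}+1$ applications of \eqref{Rinv} give $|\log(R_n(\theta)/R_n(\theta'))|\le C+Ca_{n+1}\ell$. This settles the remaining case. \bsq

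\begin{theorem}\label{crit}
Let $H_n=w_n/\bar w_n$. For $N\ge n_0$,
\begin{equation}\label{sum}
|\log H_N-\log H_{n_0}|\le C\sum_{n_0<n\le N}a_{n+1}\ell_{n-1}.
\end{equation}
If $\sum a_{n+1}\ell_{n-1}<\infty$, then $H_n$ converges uniformly on the circle to a function $H$ as in Theorem \ref{lin}.
\end{theorem}

\paragraph{Proof.} We have $H_n/H_{n-1}=R_n/\sigma_n$, so Lemma \ref{key} gives the estimate and the uniform convergence of $\log H_n$. The limit is invariant by \eqref{inv}. \bsq

\paragraph{Proof of Theorem \ref{lin}.} Constants may now depend on $r$. Choose $0<\gamma<\gamma'<1$ with $q_{n+1}\le q_n^{1+\gamma}$ for all large $n$. Put $M_n=\max w_n\asymp\ell_n$. Lemma \ref{key} gives
\begin{equation}\label{rec}
M_n\le M_{n-1}(\sigma_n+CM_{n-1}).
\end{equation}
Call $n$ {\em bad} if $\sigma_n<M_{n-1}^{\gamma'}$. If $n$ is not bad, then $a_{n+1}\ell_{n-1}\le C\ell_{n-1}^{1-\gamma'}$, and these bounds are summable by (iv). By Theorem \ref{crit} it suffices to show that only finitely many $n$ are bad.

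Put $u_n=\log(1/M_n)$ and $d_n=\log(M_n/\bar w_n)\ge0$. If $n$ is not bad, \eqref{rec} gives $d_n\le d_{n-1}+C\ell_{n-1}^{1-\gamma'}$. If $n$ is bad, it gives
$$u_n\ge(1+\gamma')u_{n-1}-C.$$
Since $u_n+d_n=\log q_{n+1}+O(1)$, we also have $u_n+d_n\le(1+\gamma)(u_{n-1}+d_{n-1})+C$. So for bad $n$,
\begin{equation}\label{bad}
0\le d_n\le(1+\gamma)d_{n-1}-(\gamma'-\gamma)u_{n-1}+C .
\end{equation}
Suppose that the bad indices form an infinite sequence $n_1<n_2<\cdots$. Put $U_k=u_{n_k-1}$ and $V_k=d_{n_k-1}$. As $\ell_n$ decreases to $0$, we have $U_k\to\infty$ and $U_{k+1}\ge(1+\gamma')U_k-C$. Hence $U_k\ge c(1+\gamma')^k$ for large $k$. On the other hand $V_{k+1}\le(1+\gamma)V_k+C$, so $V_k\le C(1+\gamma)^k$. For large $k$ these bounds contradict \eqref{bad} at $n=n_k$. \bsq

\section{Measure of the Spectrum}

Fix $\mu$ and write $r(\nu)=r(\mu,\nu)$. Suppose that $\rho_0=r(\nu_0)$ is irrational and that $T_{\mu\nu_0}$ preserves a function $H$ as in Theorem \ref{lin}. Define
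\begin{equation}\label{h}
h(\theta)=\int_{\pi/2}^\theta\frac{d\phi}{H(\phi)}\Big/\int_0^{2\pi}\frac{d\phi}{H(\phi)},\qquad
g_t=h\circ f_{\mu,\nu_0-t}\circ h^{-1},\qquad \beta=h(\tfrac{3\pi}2).
\end{equation}
By \eqref{der}, invariance of $H$ means that $(h\circ f_{\mu\nu_0})'=h'$. So $g_0(x)=x+\rho_0$, and $h'\,d\theta=\omega$. In the coordinate $h$ the rays $\bv_+$ and $\bv_-$ are at $0$ and $\beta$. The next lemma is a version of the formula of Brunovsk\'y \cite{Br} and Herman \cite{He77} for the derivative of the rotation number.

\begin{lemma}\label{first}
{\rm (1)} If $\max H\le M\min H$, then $|r(\nu)-\rho_0|\le M|\nu-\nu_0|$ for all $\nu$.

{\rm (2)} There is $D>0$ such that, uniformly in $x$,
$$g_t^j(x)=x+j(\rho_0+tD)+o(j|t|)\qquad\mbox{as $t\to0$ and $j\to\infty$.}$$
In particular $r'(\nu_0)=-D$.
\end{lemma}

\paragraph{Proof.} Part (1) holds because $h'\le M$ and $|\partial_\nu f|\le1$, so that $|g_t-g_0|\le M|t|$.

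For (2), let $\varphi=\partial_tg_t|_{t=0}$. By \eqref{der} it is continuous, periodic, nonnegative and not identically zero. Put $D=\int_0^1\varphi$. Given $\ep>0$, equidistribution provides $L$ with $|\sum_{i=0}^{L-1}\varphi(x+i\rho_0)-LD|\le\ep L$ for all $x$. Then for all small $t$,
$$|g_t^L(x)-x-L(\rho_0+tD)|\le2\ep L|t|.$$
Split $j$ steps into blocks of length $L$ and a remainder. The total error is at most $2\ep j|t|+O(L|t|)$, which proves (2). \bsq

\paragraph{Proof of Theorem \ref{main}(2).} Let $G\subset\Sigma_\mu$ be the set of $\nu$ for which $r(\nu)$ is irrational with $\tau(r(\nu))<3$. The continuous monotone function $r$ carries the Stieltjes measure $-dr$ to Lebesgue measure on $[0,\frac12]$. Hence $-dr$ is concentrated on $G$. By Theorem \ref{lin} and Lemma \ref{first}, $r$ has a finite derivative at every point of $G$. The singular part of $-dr$ is concentrated where the derivative is infinite, so it vanishes. Thus $r$ is absolutely continuous, and for every interval $J$,
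$$|r(J)|=\int_{J\cap G}|r'(\nu)|\,d\nu .$$
If $J$ is open and meets $\Sigma_\mu$, the left side is positive by \eqref{nonconst}. So $J\cap G$ has positive measure.

An open set meeting $\Omega_{SB}$ contains, by \eqref{nonconst} and continuity, a rectangle $J'\times J$ such that $r(\mu,\cdot)$ is nonconstant on $J$ for every $\mu\in J'$. Fubini's theorem, applied to the closed set $\Omega_{SB}$, completes the proof. \bsq

\section{Dense Orbits}

In the two lemmas of this section $\mu\ne0$ is fixed. The first adapts an estimate of Tsujii \cite{Ts}, following the proof of Matsumoto \cite{Ma}.

\begin{lemma}\label{tsu}
If $r=r(\nu)$ is irrational and $p/q=p_n/q_n$ with $n$ large, then $\nu$ is within $C|r-p/q|$ of an endpoint of $I_\mu(p/q)$.
\end{lemma}

\paragraph{Proof.} We take $r>p/q$; the other case is symmetric. Let $d$ be the smaller of $1/q$ and the distance from $\nu$ to $I_\mu(p/q)$. For $\nu\le\nu'\le\nu+d$ let $\tilde T$ and $\tilde f$ be the maps with parameter $\nu'$. Then $\tilde f\le f$ and $\tilde f^q(\theta)\ge\theta+2\pi p$ for all $\theta$. Hence
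$$f^{j-q}(\theta)+2\pi p\le\tilde f^j(\theta)\le f^j(\theta),\qquad0\le j\le q.$$
By (ii) these intervals, for $0\le j<q$, have total length at most $2\pi$. Now $\log\|T\be(\theta)\|$ is Lipschitz in $(\nu,\theta)$, and $qd\le1$. It follows that $\|\tilde T^j\be\|\asymp\|T^j\be\|$ for $0\le j\le q$. By \eqref{der} and (i),
$$-\partial_{\nu'}\tilde f^q(\theta)\ge c\sum_{j=1}^{q-1}\|T^j\be(\theta)\|^2 .$$
Integration in $\nu'$ gives $f^q(\theta)-\theta-2\pi p\ge cd\sum_{j=1}^{q-1}\|T^j\be(\theta)\|^2$. Integrate this against $\omega$. Each $\log\|T^j\be\|$ has mean zero, so Jensen's inequality yields $2\pi(qr-p)\ge cd(q-1)$. Thus $d\le C(r-p/q)$, which is less than $1/q$ for large $n$. \bsq

We next prepare the lower bound on the dimension. Let $B_M$ be the set of $\nu$ for which $r(\nu)$ is irrational and there is an invariant function $H$ with $\max H\le M\min H$. Say that $\nu$ has {\em bounded type} if $r(\nu)$ is irrational with bounded partial quotients. Call $\nu$ {\em regular} if in addition $S^m\bv_+\ne\bv_-$ for all $m\in\ZZ$. The last condition excludes only countably many $\nu$, by the strict monotonicity in \eqref{der}.

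Fix $0<s<1$. Jarn\'{\i}k \cite{Ja} proved that the compact set of irrationals in $(0,1)$ with partial quotients at most $L$ has dimension tending to $1$ as $L\to\infty$. By Frostman's lemma, for some $L$ this set carries a probability measure $\lambda$ with $\lambda(J)=O(|J|^s)$ for all intervals $J$.

\begin{lemma}\label{loc}
Let $\nu_0$ be regular and let $M\ge1$. There are constants $K,K'$ such that for infinitely many $q$ one can find

{\rm (1)} a closed interval $W\subset[\nu_0-Kq^{-2},\nu_0+Kq^{-2}]$ disjoint from $B_M$, and

{\rm (2)} a probability measure $\lambda_W$, whose support consists of interior points of $W$ of bounded type, with $\lambda_W(J)\le K'(q^3|J|)^s$ for all intervals $J$.
\end{lemma}

\paragraph{Proof.} Let $\rho_0=r(\nu_0)=[0;a_1,a_2,\ldots]$. By Theorem \ref{lin} we may use the notation \eqref{h}, and $\beta\notin\ZZ\rho_0+\ZZ$. We first recall why $\langle q_n\beta\rangle$ does not tend to $0$. If it did, the nearest integers $j_n$ to $q_n\beta$ would eventually satisfy $j_{n+1}=a_{n+1}j_n+j_{n-1}$, because the $a_n$ are bounded. Then $j_n=kp_n+lq_n$ with fixed integers $k,l$, and so $\beta=k\rho_0+l$.

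Hence for some $\delta>0$ there are infinitely many $n$ with $\langle q_n\beta\rangle\ge\delta$. Take such an $n$ large, and write $p/q=p_n/q_n$. For a large integer $K$ let
$$W=\{\nu:\ r(\nu)=[0;a_1,\ldots,a_n,y]\ \mbox{ with } Kq\le y\le2Kq\}.$$
On $W$ we have $|r-p/q|\le1/(Kq^3)$ and $|r-\rho_0|\le2/q^2$. Since $r$ is monotone and $r'(\nu_0)=-D$, it follows that $|\nu-\nu_0|\le3/(Dq^2)$. We require $K\ge3/D$.

\medskip\noindent{\em Step 1: $W$ misses $B_M$.} Let $\nu=\nu_0-t\in W$. Lemma \ref{first}(2) gives $\rho_0+tD=p/q+o(q^{-2})$, and then
$$g_t^j(x)=x+jp/q+o(1/q)\qquad(0\le j\le q),$$
uniformly as $n\to\infty$. So if $|x|\le\delta/(2q)$ and $0\le j<q$, then $g_t^j(x)$ is congruent to neither $0$ nor $\beta$ modulo $1$, except when $j=x=0$. Put $\bv(\xi)=(\xi,1)$ and $T=T_{\mu\nu}$. It follows that for some $c_0>0$, depending only on $\nu_0$, the function $\det(\bv(\xi),T^q\bv(\xi))$ is a quadratic polynomial on each of $[-c_0/q,0]$ and $[0,c_0/q]$. By Lemma \ref{shear}, with $\kappa=1$, the two polynomials differ by $2\mu\xi\det(\bv(\xi),T^q\bv_+)$.

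Suppose that $\nu\in B_M$. The vector $T^q\bv_+$ is nearly vertical, with norm $\asymp1$ by (i). So the coefficients of $\xi^2$ in the two polynomials differ by at least $c|\mu|$. On the other hand, the invariant measure of $S$ has density at least $1/(2\pi M)$, so $\ell_n\le2\pi M\eta_n\le2\pi M/(Kq^2)$. Each polynomial is therefore bounded by $CM/(Kq^2)$ on its interval, and its coefficient of $\xi^2$ is at most $CM/(Kc_0^2)$ in modulus. This is a contradiction once $K$ is large. We fix such a $K$.

\medskip\noindent{\em Step 2: the measure.} Let $y=a+x$, where $a$ is uniformly distributed on the integers in $[Kq,2Kq)$ and $x$ is independent with law $\lambda$. Let $\lambda_W$ be the law of the corresponding $\nu$. Implied constants may now depend on $\nu_0,K,\lambda$, but not on $n$. An interval of $y$ of length $z$ has mass $O((z/q)^s)$, as one sees separately for $z\le1$ and $z\ge1$. Also $|dr/dy|\asymp q^{-4}$. So an interval of rotation numbers of length $z$ has mass $O((q^3z)^s)$.

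By Lemma \ref{first}(1) it remains to show that the support of $\lambda_W$ lies in $B_{M'}$, with $M'$ independent of $n$. Let $\nu$ be in the support. All partial quotients of $r(\nu)$ are $O(1)$, except the $(n+1)$st, which is $O(q)$. The oscillation of $\log H_{n_0}$ is $O(1)$, since $\nu$ is close to $\nu_0$. By (iv) and \eqref{sum} with $N=n-1$, the oscillation of $\log H_{n-1}$ is $O(1)$, and so $\ell_{n-1}=O(1/q)$. Hence the one exceptional term of the series in Theorem \ref{crit} is $O(1)$, and so is the whole series. That theorem gives the required $M'$. \bsq

\paragraph{Proof of Theorem \ref{dense}.} (1) For each $M$, the set of $\nu\in\Sigma_\mu$ with $\|T^j\bv\|\le M\|\bv\|$ for all $\bv$ and all $j\ge0$ is closed. By (A) and (B) it contains no endpoint of a nondegenerate rotation interval, so by \S4 it is nowhere dense in $\Sigma_\mu$. The points with rational rotation number form a countable subset of the perfect set $\Sigma_\mu$. Outside all these sets, $r$ is irrational and no function $H$ exists. So there is a dense orbit, by (D).

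\medskip
(2) Let $\tau_0>\tau_1>2$. By Lemma \ref{tsu}, if $\tau(r(\nu))\ge\tau_0$ then $\nu$ lies within $Cq^{-\tau_1}$ of an endpoint of $I_\mu(p/q)$ for infinitely many $p/q$. The series $\sum_q q\cdot q^{-\tau_1d}$ converges for $d>2/\tau_1$. Hence
\begin{equation}\label{up}
\dim\{\nu:\ r(\nu)\mbox{ is irrational},\ \tau(r(\nu))\ge\tau_0\}\le2/\tau_0 .
\end{equation}
With Theorem \ref{lin} this gives $\dim D_\mu\le2/3$.

For the lower bound we use a construction modelled on the mass transference principle of Beresnevich and Velani \cite{BV}. Fix $0<s'<2s/3$. We construct compact sets $X_1\supset X_2\supset\cdots$ with $X_M\cap B_M=\emptyset$, and measures $\lambda_M$ supported in the interior of $X_M$. Each $\lambda_M$ is a finite positive combination of measures $\lambda_W$. To begin, apply Lemma \ref{loc} with $M=1$ at any regular point, and put $X_1=W$ and $\lambda_1=\lambda_W$.

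Suppose $\lambda_M$ is given. It satisfies $\lambda_M(J)=O(|J|^s)$, so almost every point $\nu_0$ of its support is regular. Apply Lemma \ref{loc} at each such $\nu_0$, with $M+1$ in place of $M$, and put $V=[\nu_0-Kq^{-2},\nu_0+Kq^{-2}]$. For every interval $J$,
$$\lambda_M(V)\,\lambda_W(J)\le K''q^{-2s}\min\{1,(q^3|J|)^s\}\le K''q^{3s'-2s}|J|^{s'},$$
with $K''$ independent of $q$ and $J$. Retain only those $q$ so large that $K''q^{3s'-2s}\le2^{-M}$ and $V\subset X_M$. By Vitali's covering theorem for Radon measures \cite[Theorem 2.8]{Mat}, finitely many disjoint retained intervals $V_i$ carry at least the fraction $1-2^{-M}$ of the mass of $\lambda_M$. Set
$$X_{M+1}=\bigcup_iW_i,\qquad\lambda_{M+1}=\sum_i\lambda_M(V_i)\,\lambda_{W_i}.$$
An interval $J$ contains all but at most two of the $V_i$ that it meets. Therefore
$$\lambda_{M+1}(J)\le\lambda_M(J)+2^{1-M}|J|^{s'}.$$

Let $\lambda_\infty$ be a weak limit point of the $\lambda_M$. Its mass is at least $\prod(1-2^{-M})>0$, and $\lambda_\infty(J)=O(|J|^{s'})$. Its support lies in $\Sigma_\mu$ and misses every $B_M$. By (D), all but countably many points of the support belong to $D_\mu$. Thus $\dim D_\mu\ge s'$, and $s'$ can be taken arbitrarily close to $2/3$.

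Finally, for $\tau_0>3$ the set in \eqref{up} has dimension less than $2/3$. So $D_\mu$ contains points with $\tau(r)<\tau_0$, and Theorem \ref{lin} is false with $\tau_0$ in place of $3$.

\medskip
(3) Let $\nu=0$ and $\mu>0$. Then $x_{j-1}+x_{j+1}=\mu|x_j|$, so $x_{j-1}|x_{j-1}|+x_{j+1}|x_{j+1}|\ge0$, with equality only if $x_j=0$. By \eqref{der}, $f^N$ is strictly decreasing in $\mu$ when $N$ is a positive multiple of $4$. In particular $r(\mu,0)$ is nonincreasing, as was shown in \cite{BBR}, and it goes from $\frac14$ to $0$ on $[0,2]$.

We claim that the fractions which are not the rotation number of any $T_{\mu0}$ of finite order are dense in $(0,\frac14)$. Take $p/q$ in this interval with $q$ odd, and suppose that it is such a rotation number. By Lemma \ref{fin}(1) and the Chinese remainder theorem, $S^m\bv_+=\bv_-$ for some multiple $m$ of $4$ with $0<m<4q$. Suppose that $p'/q'<\frac14$ is also such a rotation number, with $qp'-pq'=1$ and parameter $\mu'$. Repeat the derivation of \eqref{two} with the exponents $m$ and $4q-m$. The two left sides are now positive integers with sum $4$, so the first, $d=mp'-j-kq'$, lies in $\{1,2,3\}$. Since $qp'\equiv1\pmod{q'}$, we get $(m-dq)p'\equiv j\pmod{q'}$. That is, $S^N\bv_+=\bv_-$ at $\mu'$, where $N=m-dq\ne0$.

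For each of the finitely many possible sign sequences, the first coordinate of $T^N\bv_+$ is a polynomial in $\mu'$ with leading coefficient $\pm1$. So there are only finitely many such $\mu'$. As infinitely many fractions $p'/q'$ with $qp'-pq'=1$ converge to $p/q$, the claim follows.

Let $X$ be the set of $\mu\in[0,2]$ near which $r(\mu,0)$ is not constant. It is nonempty and perfect, and only countably many of its points have rational rotation number. By the claim and (B), the parameters with an unbounded forward orbit are dense in $X$. The argument of (1) now shows that a residual subset of $X$ gives maps with a dense orbit. \bsq

\section{Periodic Maps}

We first show that the rotation number cannot stay at an irrational value along a curve on which $S^m\bv_+=\bv_-$.

\begin{lemma}\label{count}
Fix an irrational $\rho$ and an integer $m\ge1$. Only countably many $(\mu,\nu)$ satisfy both $r=\rho$ and $S^m\bv_+=\bv_-$.
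\end{lemma}

\paragraph{Proof.} For such a parameter we may use (E) and \eqref{h}. Here $\beta$ is the fractional part of $m\rho$. For $t\in\RR/\ZZ$ let $\Gamma(t)$ be the point with argument $h^{-1}(t)$ on the invariant circle through $\bv_+$. Then $\Gamma$ is continuous and piecewise smooth, $T\Gamma(t)=\Gamma(t+\rho)$, and $\det(\Gamma,\Gamma')$ is constant. Hence
$$\Gamma''+Q\Gamma=0$$
in the sense of distributions, for a unique finite signed measure $Q$.

Away from $t=0$ and $t=\beta$, the curve $\Gamma(t+\rho)$ is locally a linear image of $\Gamma(t)$, so it satisfies the same equation. Thus $Q(\cdot+\rho)-Q$ is supported on $\{0,\beta\}$. Its total mass is zero, so it equals $\alpha(\delta_0-\delta_\beta)$ for some real $\alpha$. The measure $Q_0=\sum_{j=1}^m\delta_{j\rho}$ satisfies $Q_0(\cdot+\rho)-Q_0=\delta_0-\delta_\beta$. So $Q-\alpha Q_0$ is invariant under an irrational rotation, and
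$$Q=\Lambda\,dt+\alpha Q_0\qquad\mbox{for some }\Lambda\in\RR .$$

The first coordinate $u$ of $\Gamma$ is negative on $(0,\beta)$, positive on $(\beta,1)$, and zero at the endpoints. Therefore $\Lambda=\Lambda_1(\alpha)=\Lambda_2(\alpha)$, where $\Lambda_1$ and $\Lambda_2$ are the lowest Dirichlet eigenvalues of $-d^2/dt^2-\alpha Q_0$ on these two intervals. These eigenvalues are simple, so they are real-analytic functions of $\alpha\in\RR$ \cite[VII.4]{Ka}. The functions depend only on $\rho$ and $m$. They are not identical, since $\beta$ is irrational and so
$$\Lambda_1(0)=\pi^2/\beta^2\ne\pi^2/(1-\beta)^2=\Lambda_2(0).$$
This leaves countably many possible $\alpha$. Each determines $\Lambda$, and then determines $u$ up to a positive factor, because $u(0)=0$ and $u'(0)<0$. Finally $u$ determines $(\mu,\nu)$ through the identity $u(t+\rho)+u(t-\rho)=\mu|u(t)|+\nu u(t)$. \bsq

\paragraph{Proof of Theorem \ref{per}.} Since $\Omega_{SB}$ is closed, it suffices to find a point of $\Omega_P$ in any open set $U$ that meets $\Omega_{SB}$. By \eqref{nonconst}, $U$ contains a point $(\mu,\nu_0)$ of bounded type. Use the notation \eqref{h} at this point.

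\medskip\noindent{\em Step 1. There are $(\mu,\nu_1)\in U$ and $m\ge2$ such that $S^m\bv_+=\bv_-$ at $(\mu,\nu_1)$, and $r(\nu_1)$ is either irrational or has denominator at least $m+2$.}

If $\beta\equiv m\rho_0\pmod1$ for some $m\ge2$, take $\nu_1=\nu_0$. Otherwise $\langle\beta-m\rho_0\rangle>0$ for all $m\ge-1$, because $S^m\bv_+\ne\bv_-$ when $|m|\le1$. The infimum of these numbers is $0$. So there are arbitrarily large $m$ with
\begin{equation}\label{best}
\langle\beta-m\rho_0\rangle<\langle\beta-m'\rho_0\rangle\qquad\mbox{for all }-1\le m'<m .
\end{equation}
For such $m$ choose $k\in\ZZ$ so that $e=\beta+k-m\rho_0$ has $|e|=\langle\beta-m\rho_0\rangle$. By Lemma \ref{first}(2) and the intermediate value theorem, there is $t=(1+o(1))\,e/(mD)$ with $g_t^m(0)=\beta+k$. Put $\nu_1=\nu_0-t$. For large $m$ the point $(\mu,\nu_1)$ lies in $U$, it has $S^m\bv_+=\bv_-$, and
$$r(\nu_1)-\rho_0=(1+o(1))\,e/m .$$
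Suppose that $r(\nu_1)=p/q$ with $q\le m+1$. Then $p-q\rho_0=\chi e$ with $0<\chi<2$, and
$$|\beta+k-p-(m-q)\rho_0|=|1-\chi|\,|e|<|e| .$$
This contradicts \eqref{best}.

\medskip\noindent{\em Step 2.} If $r(\nu_1)$ is rational, then $(\mu,\nu_1)\in\Omega_P$ by Lemma \ref{fin}(2). Suppose it is irrational. Since $\partial_\nu f^m<0$, the implicit function theorem gives an arc in $U$ through $(\mu,\nu_1)$ on which $S^m\bv_+=\bv_-$. By Lemma \ref{count}, $r$ is not constant on this arc. So it takes there a rational value with denominator at least $m+2$, and Lemma \ref{fin}(2) again gives a point of $\Omega_P$. \bsq

\section{Concluding Remarks}

The existence of localized states was left open in \cite{LR3}, where it is noted that they would require an irrational rotation number and a dense orbit. Although such maps exist, they have no localized states. Indeed Denjoy's inequality (i) shows that no nonzero orbit tends to $0$ when $r$ is irrational.

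Theorems \ref{lin} and \ref{dense} do not determine $\Omega_B$ completely. By (E), invariant circles can occur without any Diophantine condition, and Theorem \ref{crit} gives only a sufficient condition for them. The proof of Lemma \ref{loc} suggests that an exact criterion must involve $\langle q_n\beta\rangle$ as well as the partial quotients of $r$.

Our proof of Theorem \ref{main}(2) gives no numerical lower bound. The computations in \cite{LR3} indicate that $Spec_\infty[1]$ has measure close to $2$, and that the measure decreases with $\mu$ for small $\mu>0$. We have not proved either statement.

\end{document}
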